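\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\up}{\mathord{\uparrow}}
\newcommand{\dn}{\mathord{\downarrow}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}

\title[Weakly mixing piecewise isometries]{Weakly mixing piecewise isometries of\\ Euclidean, spherical and hyperbolic polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Invertible \emph{piecewise isometries} (PWIs) with irrational rotations usually display periodic islands, and these rule out ergodicity. We show that islands can be avoided altogether. Every polytope of dimension at least two in Euclidean, spherical or hyperbolic space, including the whole sphere, carries a bijective PWI with finitely many convex atoms that has no periodic points and is weakly mixing, even on the bundle of orthonormal frames. Outside two segments, on which the map is an interval exchange, every orbit is dense and volume is the only invariant probability measure. In the plane, the rotation angles can be taken to be multiples of any prescribed irrational angle. The maps are obtained by walking around the trees of a non-invertible PWI that folds its domain towards an embedded interval exchange.
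\end{abstract}

\maketitle

\section{Introduction}

A \emph{piecewise isometry} (PWI) cuts a region into finitely many pieces and moves each of them rigidly \cite{Go}. Planar PWIs describe overflow oscillations in digital filters \cite{ACP}, and PWIs of the hemisphere model the mixing of granular material by cutting and shuffling \cite{PUOL}. In dimension one the invertible PWIs are the \emph{interval exchange transformations} (IETs). A typical irreducible IET is minimal \cite{Ke}, uniquely ergodic \cite{Ma,Ve} and, unless it is a rotation, weakly mixing \cite{AF}. In this paper we ask whether these properties can occur at all in higher dimension when the pieces rotate in an essential way.

We use the following definitions. Let $n\geq 2$, let $X$ be the Euclidean space $\mathbb E^n$, the sphere $\mathbb S^n$ or the hyperbolic space $\mathbb H^n$, and let $G$ be its group of orientation preserving isometries. A \emph{cell} is a bounded intersection of finitely many open or closed half-spaces; on the sphere we require it to lie in an open hemisphere. A \emph{polyhedral set} is a finite union of cells, and a \emph{polytope} is a non-empty finite union of closed $n$-simplices. In particular $\mathbb S^n$ and its hemispheres are polytopes. A map $T$ on a polyhedral set $M$ is a PWI if $M$ has a finite partition into cells $M_j$, the \emph{atoms}, such that
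\[
T(z)=g_jz\quad\text{for } z\in M_j,\qquad g_j\in G.
\]
A bijective PWI of $M$ preserves volume. We identify $G$ with the bundle $\pi:G\to X$ of oriented orthonormal frames. The \emph{frame extension} of $T$ is the map $\hat T(u)=g_ju$, for $\pi(u)\in M_j$. If $T$ is bijective, then $\hat T$ preserves Haar measure on $\pi^{-1}(M)$. When $n=2$ it is the derivative of $T$ acting on unit tangent vectors.

PWIs have zero topological entropy \cite{Bu}. Those that only translate can be minimal and ergodic: translations of a torus give examples, and others are constructed in \cite{AKY}. Rotations change the picture. A periodic point in the plane whose orbit avoids the boundaries of the atoms is surrounded by a periodic \emph{island}. The islands lie outside the \emph{exceptional set}, which is the closure of the union of all preimages of these boundaries. For some rational rotations the islands have full measure \cite{AKT}. Goetz and Quas \cite{GQ} found islands in every neighbourhood of infinity for invertible piecewise rotations of two half-planes. For irrational rotations, computations suggest that the exceptional set may have positive area \cite{ACP,AFu}, but also that invariant curves may split it into many invariant parts \cite{AG,AGPR}. Peres and Rodrigues \cite{PR} proved non-ergodicity for a family of translated cone exchanges. On the hemisphere, Lynn, Ottino, Umbanhowar and Lueptow \cite{LOUL} found maps whose exceptional set is not ergodic, and others where the computations are consistent with its ergodicity.

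This leaves a basic existence problem. Can a PWI of a spherical or hyperbolic polygon be ergodic? Can a planar PWI be ergodic when its rotations cannot be reduced to a finite group by a change of frames? We know of no earlier example of either kind. We answer both questions positively, in every dimension, and prove the following.
\begin{itemize}
\item Theorem \ref{t:main} gives, on every polytope $M\subseteq X$, a bijective PWI with no periodic points whose frame extension is weakly mixing. Outside two invariant segments, every orbit is dense and normalized volume is the only invariant probability measure.
\item The same theorem shows that, for a planar polygon and any $\theta\notin\pi\mathbb Q$, all rotation angles can be integer multiples of $\theta$.
\item Corollary \ref{c:exc} shows that the exceptional set of these maps is all of $M$, and that they preserve no measurable field of finitely many directions.
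\end{itemize}

The construction starts from a PWI $D$ that is not invertible. It carries an irrational rotation on a segment, and it folds many thin cones with a common vertex on this segment onto one another. Every orbit of $D$ converges to the segment. After rescaling, the first return map to the cones is strongly expanding, and this gives us control of the orbits that eventually merge. These orbits form trees, and walking around the trees defines an invertible PWI.

Several ingredients come from earlier work. Cones rotating about a point of a segment that carries a $2$-IET appear in \cite[Section 5.2]{AGPR} and in \cite{PR}, and we keep the term \emph{baseline} of \cite{AGPR} for this segment. Walking around a tree is a classical device. It is used to make computations reversible in \cite{LMT}, and to construct spanning paths in \cite{Se,GL}. Our counting estimate is of the kind used for piecewise expanding maps \cite{GB}. To exclude eigenvalues we produce return times that differ by one, as in Chacon's example \cite{Ch}.

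The plan of the paper is as follows. Section \ref{s:fold} defines the folding map $D$. Section \ref{s:growth} proves growth and covering estimates for its return map. In Section \ref{s:contour} we pass to an invertible map and determine its orbits and invariant measures. In Section \ref{s:wm} we transfer this map to an arbitrary polytope and obtain weak mixing. Section \ref{s:questions} lists some problems that remain open.

\section{Folding towards an embedded interval exchange}\label{s:fold}

In this section we construct the non-invertible map. Throughout Sections \ref{s:fold} and \ref{s:growth}, the letters $C$ and $c$ denote positive constants that depend only on $n$ and may change from line to line.

Fix a point of $X$ and use the projective chart centred there: the identity, gnomonic or Klein chart, according to the geometry. Hyperplanes of $X$ are affine in this chart, and the stabilizer $\SO(n)$ of the origin acts linearly. Write $z=(x,y)\in\R\times\R^{n-1}$, let $\|z\|$ be the Euclidean norm, and let $|y|$ be the maximum norm. Let $a_t\in G$ be the translation by $t$ along the $x$-axis. The point $[s,\xi]=a_s(0,\xi)$ has coordinates
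\[
x=\frac{\sn s}{\cs s},\qquad y=\frac{\xi}{\cs s},
\]
where $(\sn s,\cs s)$ is $(s,1)$, $(\sin s,\cos s)$ or $(\sinh s,\cosh s)$. Thus $a_t[s,\xi]=[s+t,\xi]$. We call $h=|\xi|$ the \emph{height} of the point.

Choose $\ell>0$ so small that, on the ball $\|z\|\le 100n\ell$, the chart distorts distances by a factor of at most $1.01$, the functions $\cs s$ and $(\sn s)/s$ lie in $[0.99,1.01]$, and $h$ is $2$-Lipschitz. The constructions of Sections \ref{s:fold}--\ref{s:contour} take place in this ball. Distances, volumes and the balls $B(z,t)$ are those of $X$.

We will use a standard consequence of Steiner's formula and the monotonicity of surface area. If $Z$ is convex, $\diam Z\le d$ and $t\le d$, then
\begin{equation}\label{e:steiner}
\vol\{z:\dist(z,\partial Z)\le t\}\le Ctd^{\,n-1}.
\end{equation}
In particular, if $\vol Z>0$, then $Z$ contains a ball of radius $c\vol(Z)/d^{\,n-1}$.

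Define the domain, the \emph{baseline} and the \emph{window} by
\[
P=\{0\le s<\ell,\ |y|\le3\ell\},\qquad I=P\cap\{h=0\},\qquad W=P\cap\{x<|y|\}.
\]
These sets are polyhedral. Put $P^*=P\setminus I$. We write $W[a,b]$ and $W(0,b]$ for the parts of $W$ with height in the given interval. On $W$ we have
\begin{equation}\label{e:norm}
h/2\le\|z\|\le2\sqrt n\,h .
\end{equation}
Points of $P\setminus W$ have height less than $2\ell$. If $0<h=|\xi|\le2\ell$, then $[s,\xi]\in P$ for all $s\in[0,\ell)$, and the \emph{slice} of $W$ at $\xi$ is
\begin{equation}\label{e:slice}
\{[s,\xi]:0\le s<w\},\qquad\text{where } h/2\le w\le 2h .
\end{equation}

Let $\alpha=(\sqrt5-1)/2$. For a point $[s,\xi]$ with $0<h\le2\ell$, let $E[s,\xi]$ be the first of the points
\[
[\,s+j\ell\alpha \bmod \ell,\ \xi\,],\qquad j\geq0,
\]
that belongs to $W$. Here residues are taken in $[0,\ell)$. We call the corresponding $j$ the \emph{entry time}.

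\begin{lemma}\label{l:entry}
The map $E$ has the following properties.
\begin{enumerate}
\item[(a)] The entry time is at most $12\ell/h$.
\item[(b)] If $J$ is an interval of length at least $36|\xi|$, then $E$ maps $\{[s,\xi]:s\in J\}$ onto the slice of $W$ at $\xi$.
\item[(c)] Let $Z$ be convex, with $\diam Z\le\lambda\le\ell$ and with heights in $[\lambda,2\lambda]$. Then $Z$ is a disjoint union of at most $C$ convex sets, on each of which $E$ equals some $a_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use two facts about the rotation by $\ell\alpha$ on $\R/\ell\Z$. First, $\dist(j\alpha,\Z)\geq1/(3j)$ for $j\ge1$. Second, any $N$ consecutive points of an orbit meet every half-open arc of length $6\ell/N$. For the latter, take a convergent $p/q$ of $\alpha$ with $N/2\le q\le N$, and note that $|j\alpha-jp/q|<1/q$ for $0\le j<q$.

Part (a) follows from the second fact with $N=\lceil 6\ell/w\rceil$ and \eqref{e:slice}.

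For (b), take $s\in[0,w)$ and $N=\lceil\ell/(3w)\rceil$. By the first fact, none of the points $s-j\ell\alpha$ with $0<j<N$ lies in $[0,w)$ modulo $\ell$. Since $6\ell/N\le18w\le36|\xi|$, one of the points $s-j\ell\alpha$ with $0\le j<N$ lies in $J$ modulo $\ell$. Its first entry is $s$.

For (c), consider the numbers $t=\ell(j\alpha-m)$, with $m\in\Z$ and $0\le j\le12\ell/\lambda$. They are $\lambda/36$-separated. Those for which $a_tZ$ meets $W$ lie in an interval of length $C\lambda$, so there are at most $C$ of them. For $z\in Z$ we have $E(z)=a_tz$, where $t$ is the one with least $j$ such that $a_tz\in W$. It therefore suffices to cut $Z$ along the hyperplanes that define these sets $a_{-t}W$.
\end{proof}

We now define the fold. Let $\delta>0$ be small in terms of $n$; finitely many such conditions will be imposed below. Choose a maximal set $u_1,\dots,u_p$ of unit vectors whose mutual angles are at least $2\delta$. Partition $\R^n\setminus\{0\}$ into the corresponding Voronoi cones $V_1,\dots,V_p$, breaking ties by the smallest index. Each $V_i$ is convex. It contains the vectors at angle less than $\delta$ from $u_i$, and all its vectors are at angle at most $2\delta$ from $u_i$. Number the vectors so that $u_1$ and $u_2$ are at angle at most $10\delta$ from $(1/2,1,0,\dots,0)$.

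Let $e_1=(1,0,\dots,0)$. Choose $\rho_0,\rho_1,\dots,\rho_p\in\SO(n)$ such that
\begin{equation}\label{e:rho}
\begin{gathered}
\delta<\angle(\rho_0e_1,e_1)<2\delta,\qquad \angle(\rho_iu_i,e_1)<\delta/10\quad(1\le i\le p),\\
\rho_1\text{ and }\rho_2\text{ generate a dense subgroup of }\SO(n).
\end{gathered}
\end{equation}
This is possible because the first line consists of non-empty open conditions, and almost every pair in $\SO(n)$ generates a dense subgroup \cite{Au}. If $n=2$ and $\theta\notin\pi\mathbb Q$, we can instead take all the $\rho_i$ to be rotations by non-zero multiples of $\theta$.

Set
\[
\gamma=\frac{\delta}{10\sqrt n},\qquad V_0=\{|y|\le\gamma x/2\},
\]
and for $z\in W\cap V_i$, $i\geq 1$, define
\[
F(z)=\begin{cases}\rho_iz,&\rho_iz\notin V_0,\\ \rho_0\rho_iz,&\rho_iz\in V_0.\end{cases}
\]
Thus each $V_i$ is turned into a thin cone around the baseline, and the core of this cone is then moved aside. The angle between $F(z)$ and $e_1$ lies in $[c\delta,3\delta]$. By \eqref{e:norm},
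\begin{equation}\label{e:height}
c\delta\,h(z)\le h(F(z))\le C\delta\,h(z).
\end{equation}
We take $\delta$ so small that $h(F(z))\le h(z)/8$.

The \emph{folding map} $D:P\to P$ is defined as follows. On $P\setminus W$ it sends $[s,\xi]$ to $[s+\ell\alpha\bmod\ell,\xi]$. On $W$ it applies $F$ and then reduces $s$ modulo $\ell$. It is a PWI, it maps $P^*$ into $P^*$, and its restriction to $I$ is a minimal $2$-IET. Its first return map to $W$ is
\[
D_W=E\circ F .
\]

\begin{lemma}\label{l:finite}
The height tends to zero along every forward orbit of $D$. For each $z\in P^*$, the set
\[
\mathcal T(z)=\{z'\in P: D^jz'=z\text{ for some }j\geq0\}
\]
is finite.
\end{lemma}

\begin{proof}
The height never increases, and it is divided by at least $8$ at each visit to $W$. By Lemma \ref{l:entry}(a), for every $\varepsilon>0$ there is an $N$ such that $h\circ D^N<\varepsilon$ on $P$. Taking $\varepsilon=h(z)$ bounds $j$ in the definition of $\mathcal T(z)$, and $D$ is finite-to-one.
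\end{proof}

\section{Growth and covering for the return map}\label{s:growth}

In this section we show that $D_W$ behaves like an expanding map when lengths are measured relative to the height. We first count the pieces into which it cuts a convex set. We then show that the images of a ball cover all of $W$ near its vertex.

Call a non-empty convex Borel set $Z\subseteq W$ \emph{admissible} if $\sup_Zh\le2\inf_Zh$. Its \emph{level} is the integer $k$ with $2^{-k-1}<\sup_Zh\le2^{-k}$. By \eqref{e:norm}, its diameter is at most $C2^{-k}$.

\begin{lemma}\label{l:cut}
Let $Z\subseteq W$ be a convex Borel set, and suppose that $\diam Z\le50\delta\|z\|$ for some $z\in Z$. Then $Z$ is a disjoint union of at most $C$ convex sets, on each of which $D_W$ is given by a single isometry $a_t\rho_i$ or $a_t\rho_0\rho_i$ and has admissible image.
\end{lemma}

\begin{proof}
The directions of the points of $Z$ lie within $C\delta$ of that of $z$, so $Z$ meets at most $C$ of the cones $V_i$. Cut each intersection along the hyperplanes that define $\rho_i^{-1}V_0$. This gives at most $C$ convex sets on which $F$ is a single rotation. Each image has diameter at most $C\delta\|z\|$, and its heights lie between $c\delta\|z\|$ and $C\delta\|z\|$. A grid of cubes cuts it into at most $C$ sets to which Lemma \ref{l:entry}(c) applies. Finally, $E$ preserves heights.
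\end{proof}

It is essential that the constant in Lemma \ref{l:cut} does not depend on $\delta$.

\begin{proposition}\label{p:growth}
There is a constant $A$, depending on $\delta$, with the following property. Every admissible set $Q_0$ has, for all large $k$, a finite partition $\mathcal P_k(Q_0)$ into convex sets such that:
\begin{enumerate}
\item[(a)] on each $Q\in\mathcal P_k(Q_0)$ some iterate of $D_W$ is given by a single isometry $g_Q$, and $g_QQ$ is an admissible subset of $W[2^{-k}/A,2^{-k}]$;
\item[(b)] $\limsup_{k\to\infty}2^{-nk}\,\#\mathcal P_k(Q_0)\le A\vol Q_0$;
\item[(c)] if $\vol Q_0>0$ and $k$ is large, then the elements of $\mathcal P_k(Q_0)$ that contain a ball of radius $2^{-k}/A$ have total volume at least $\frac12\vol Q_0$.
\end{enumerate}
\end{proposition}

We call the elements in (c) \emph{fat}.

\begin{proof}
We build a tree of convex subsets of $Q_0$, with root $Q_0$. Each of these \emph{pieces} is mapped isometrically onto an admissible set by an iterate of $D_W$, and we give it the level of this image.

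Let $Q$ be a piece of level $j$, with image $Z$. Cut $Z$ by a grid of cubes of Euclidean diameter $\delta2^{-j}$. By \eqref{e:steiner}, the number of cubes that meet $Z$ is at most
\begin{equation}\label{e:children}
C\big(\delta^{-n}2^{nj}\vol Q+\delta^{-(n-1)}\big).
\end{equation}
Apply Lemma \ref{l:cut} to the part of $Z$ in each cube, and pull the resulting sets back to $Q$. These are the children of $Q$, and their number also has a bound of the form \eqref{e:children}. By \eqref{e:height}, the level $k$ of a child satisfies
\begin{equation}\label{e:levels}
c\delta\le2^{j-k}\le C\delta .
\end{equation}
For small $\delta$ this gives $k>j$, so pieces of equal level are disjoint. Moreover, for a given $k$ at most $C$ integers $j$ satisfy \eqref{e:levels}.

Let $b_k$ be $2^{-nk}$ times the number of pieces of level $k$. Suppose that $k$ exceeds the level of $Q_0$. Summing \eqref{e:children} over the possible parents gives
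\[
b_k\le C\vol Q_0+C\delta\max_j b_j,
\]
where $j$ satisfies \eqref{e:levels}. Take $\delta$ so small that $C\delta\le1/2$. Then $(b_k)$ is bounded, and $\limsup b_k\le2C\vol Q_0$.

Let $\mathcal P_k(Q_0)$ consist of the pieces of level at least $k$ whose parent has level less than $k$. They partition $Q_0$, and their levels exceed $k$ by an amount bounded in terms of $\delta$. This proves (a) and (b).

By \eqref{e:steiner}, an element that contains no ball of radius $2^{-k}/A'$ has volume at most $C2^{-nk}/A'$. In view of (b), such elements have total volume at most $\frac12\vol Q_0$ when $A'$ is a large multiple of $A$ and $k$ is large. Replacing $A$ by $A'$ proves (c).
\end{proof}

For $Z,Z'\subseteq W$ and $\rho\in\SO(n)$, write $Z\xrightarrow{\rho}Z'$ if every point of $Z'$ equals $D_W(z)$ for some $z\in Z$ at which $F$ is given by $\rho$. Only finitely many rotations occur as labels.

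\begin{lemma}\label{l:cover}
The following hold.
\begin{enumerate}
\item[(a)] If $z\in V_i$, $r=\|z\|$ and $B(z,25\delta r)\subseteq W$, then $B(z,25\delta r)\xrightarrow{\rho_i}W[\gamma r,4\gamma r]$.
\item[(b)] If $0<2a\le b\le\ell/2$, then $W[a,b]\xrightarrow{\rho_i}W[2\gamma a,4\gamma b]$ for $i=1,2$.
\item[(c)] For every $\eta>0$ there are $m_\eta$ and $c_\eta>0$, depending also on $\delta$, with the following property. Every ball $B(z,t)\subseteq W$ with $t\geq\eta\|z\|$ is joined, by a chain of at most $m_\eta$ arrows, to a set $W[a,4a]$ with $c_\eta\|z\|\le a\le\gamma\|z\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Consider the set
\[
Z=\{|x-r|\le10\delta r,\ \gamma r\le h\le4\gamma r\}.
\]
Its points make an angle of less than $\delta/2$ with $e_1$, so $Z\subseteq\rho_iV_i$. They satisfy $|y|>\gamma x/2$, so $Z$ misses $V_0$. Since $\|\rho_iz-re_1\|\le3\delta r$, we also have $Z\subseteq\rho_iB(z,25\delta r)$. Hence $F=\rho_i$ on $\rho_i^{-1}Z$, which is a subset of the ball.

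For each $\xi$ with $\gamma r\le|\xi|\le4\gamma r$, the set $Z$ contains the points $[s,\xi]$ with $s$ in an interval of length $19\delta r\geq36|\xi|$. Now apply Lemma \ref{l:entry}(b).

(b) Let $2a\le r\le b$. By the choice of $u_1$ and $u_2$, for small $\delta$ the ball $B(ru_i,25\delta r)$ lies in $W[r/2,r]\subseteq W[a,b]$. Apply (a) and take the union over $r$.

(c) Suppose that $t<25\delta\|z\|$. One of the convex sets given by Lemma \ref{l:cut} for $B(z,t)$ has volume at least $ct^n$, and so contains a ball of radius $t'=ct$. Its image is a ball $B(z',t')\subseteq W$ with $c\delta\|z\|\le\|z'\|\le C\delta\|z\|$. For small $\delta$ it follows that
\[
t'/\|z'\|\geq2t/\|z\|.
\]
After a number of steps bounded in terms of $\eta$, this ratio is at least $25\delta$. Part (a) then applies.
\end{proof}

From now on $\delta$ is fixed. Starting from $W[a,4a]$ as in part (c), repeated use of part (b) gives the sets
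\begin{equation}\label{e:slabs}
W[a^{(m)},b^{(m)}],\qquad a^{(m)}=(2\gamma)^ma,\quad b^{(m)}=4(4\gamma)^ma .
\end{equation}
The ratio $b^{(m)}/a^{(m)}$ doubles at each step. In particular $b^{(m+1)}\geq2a^{(m)}$ for all $m$ beyond a value that depends only on $\delta$. Consecutive sets then overlap, and we obtain the following.

\begin{corollary}\label{c:cover}
For every $\eta>0$ there is $c'_\eta>0$ such that, for each ball $B=B(z,t)\subseteq W$ with $t\geq\eta\|z\|$,
\[
\bigcup_{m\geq0}D_W^m(B)\supseteq W(0,c'_\eta\|z\|].
\]
\end{corollary}

\section{The contour map and its ergodic properties}\label{s:contour}

In this section we replace $D$ by a bijective PWI on two copies of $P$ and prove that its frame extension is ergodic. The constants $C$ and $c$ may now depend on the whole construction.

Let $P_1,\dots,P_q$ be the atoms of $D$, with isometries $g_1,\dots,g_q$, and let $Y=P\times\{\up,\dn\}$. We think of $(z,\dn)$ as the step from $z$ to $Dz$, and of $(z,\up)$ as the reverse step. Given $z\in P$, list its preimages $z_1,\dots,z_m$ in the order of the atoms that contain them. The \emph{contour map} $S:Y\to Y$ is defined by
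\begin{equation}\label{e:contour}
(z,\up)\mapsto(z_1,\up),\qquad (z_i,\dn)\mapsto(z_{i+1},\up)\quad(i<m),\qquad (z_m,\dn)\mapsto(z,\dn),
\end{equation}
and by $(z,\up)\mapsto(z,\dn)$ if $m=0$.

These rules match the steps that arrive at $z$ with the steps that leave $z$, so $S$ is a bijection. The set of points having preimages in a prescribed list of atoms is polyhedral. Hence $S$ is a PWI, with isometries $g_i^{-1}$, $g_j^{-1}g_i$, $g_i$ and the identity. Its frame extension $\hat S$ is obtained from $\hat D$ by the same rules. The set $\Sigma=I\times\{\up,\dn\}$ is invariant, and $S$ acts on its two segments as $D|_I$ and its inverse.

\begin{lemma}\label{l:orbits}
Let $z\in P^*$. The orbit of $(z,\up)$ reaches $(z,\dn)$, and the orbit segment between these two points consists exactly of $\mathcal T(z)\times\{\up,\dn\}$. The full orbit of either point is
\[
\{z'\in P:D^iz'=D^jz\text{ for some }i,j\geq0\}\times\{\up,\dn\}.
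\]
The same statements hold for $\hat S$ and $\hat D$.
\end{lemma}

\begin{proof}
The first statement follows from \eqref{e:contour} by induction on the size of $\mathcal T(z)$, which is finite by Lemma \ref{l:finite}. Applying it to $D^jz$ for all $j$ shows that the orbit contains the displayed set. That set is invariant by \eqref{e:contour}. The proof for frames is identical.
\end{proof}

\begin{proposition}\label{p:minimal}
The map $S$ has no periodic points, and the full orbit of each point of $Y\setminus\Sigma$ is dense in $Y$.
\end{proposition}

\begin{proof}
Orbits in $\Sigma$ are infinite because $\alpha$ is irrational. The other orbits are infinite by Lemmas \ref{l:finite} and \ref{l:orbits}.

Let $U\subseteq P$ be a non-empty relatively open set. Since entry times are bounded away from $I$, some ball in $U$ is mapped isometrically into $W$ by an iterate of $D$. By Corollary \ref{c:cover}, the forward images of $U$ cover $W(0,\varepsilon]$ for some $\varepsilon>0$. The forward $D$-orbit of any $z\in P^*$ enters $W(0,\varepsilon]$, and so it merges with the orbit of a point of $U$. The claim follows from Lemma \ref{l:orbits}.
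\end{proof}

\begin{theorem}\label{t:ergodic}
The frame extension $\hat S$ is ergodic for Haar measure.
\end{theorem}

\begin{proof}
By Lemma \ref{l:orbits}, it suffices to show that a bounded measurable function $f$ on $\pi^{-1}(P^*)$ with $f\circ\hat D=f$ is constant almost everywhere.

Choose a smooth field of frames $\sigma(z)\in G$ with $\sigma(0)$ equal to the identity and $\sigma(a_tz)=a_t\sigma(z)$. To do so, choose it on the hyperplane $s=0$ and transport it by the $a_t$. Define $\kappa(g,z)\in\SO(n)$ by
\[
g\sigma(z)=\sigma(gz)\kappa(g,z).
\]
Then $\kappa(a_t,z)=1$, and $\kappa(\rho,0)=\rho$ for $\rho\in\SO(n)$. The pairs $(g,z)$ that occur below lie in a compact set, so $\kappa$ is uniformly Lipschitz in $z$.

Let $U$ be the left regular representation of $\SO(n)$, restricted to one of its finite dimensional isotypic subspaces. Let $\Phi(z)$ be the orthogonal projection of the function $\rho\mapsto f(\sigma(z)\rho)$ to this subspace. Then $\Phi$ is bounded, and
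\begin{equation}\label{e:equiv}
\Phi(gz)=U(\kappa(g,z))\Phi(z)
\end{equation}
for almost every $z$, whenever $g$ is the isometry by which an iterate of $D$ acts at $z$. We will show that $\Phi$ is almost everywhere on $W$ equal to a constant vector fixed by $U$. By the Peter--Weyl theorem, $f$ is then constant over $W$. Since every orbit in $P^*$ enters $W$, this will complete the proof.

Consider sets $Z_k\subseteq W(0,C2^{-k}]$, defined for an infinite sequence of integers $k$. We say that they \emph{carry} a vector $v$ if
\[
\int_{Z_k}|\Phi-v|=o(2^{-nk}).
\]
Suppose that $Z_k$ carry $v$ and that $Z_k\xrightarrow{\rho}Z_k'$. Then $Z_k'$ carry $U(\rho)v$. Indeed, $Z_k'$ is covered by the images of disjoint subsets of $Z_k$ under isometries $a_t\rho$. These preserve volume, and $\kappa(a_t\rho,z)=\kappa(\rho,z)$ tends to $\rho$ uniformly on $Z_k$. The assertion thus follows from \eqref{e:equiv}.

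We first find balls that carry a vector. Fix an admissible $Q_0$ of positive volume, and let $\Phi_Q$ denote the mean of $\Phi$ over $Q$. The diameters of the elements of $\mathcal P_k(Q_0)$ tend to zero. Approximating $\Phi$ in $L^1$ by continuous functions, we get
\[
\sum_{Q\in\mathcal P_k(Q_0)}\int_Q|\Phi-\Phi_Q|\longrightarrow0 .
\]
By Proposition \ref{p:growth}(c), there are fat elements $Q=Q(k)$ with $\int_Q|\Phi-\Phi_Q|=o(2^{-nk})$. On $Q$ the function $\kappa(g_Q,\cdot)$ varies by $O(2^{-k})$. By \eqref{e:equiv}, after passing to a subsequence, the sets $g_QQ$ carry some vector. These sets contain balls of radius $2^{-k}/A$ whose centres have norm comparable to $2^{-k}$.

Apply Lemma \ref{l:cover}(c) to these balls, and then continue with arrows labelled $\rho_1$ as in \eqref{e:slabs}. Pass to a further subsequence on which the labels of the chain do not depend on $k$. For a fixed $m$ so large that
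\begin{equation}\label{e:wide}
b^{(m+1)}\geq2a^{(m)}\qquad\text{and}\qquad b^{(m)}\geq2Aa^{(m)},
\end{equation}
we obtain sets $Z_k=W[a^{(m)},b^{(m)}]$ that carry a vector $v$. Here $a^{(m)}$ and $b^{(m)}$ depend on $k$ and are comparable to $2^{-k}$.

By Lemma \ref{l:cover}(b), the sets $W[a^{(m+1)},b^{(m+1)}]$ carry both $U(\rho_1)v$ and $U(\rho_2)v$. By the first inequality in \eqref{e:wide}, they meet $Z_k$ in volume at least $c2^{-nk}$. Hence $U(\rho_1)v=U(\rho_2)v=v$. By \eqref{e:rho}, the vector $v$ is fixed by all of $\SO(n)$. Equation \eqref{e:equiv} now shows that $|\Phi-v|$ is invariant under $D$.

Finally, let $Q_1$ be any admissible set. By the second inequality in \eqref{e:wide}, there is $k'=k+O(1)$ with $W[2^{-k'}/A,2^{-k'}]\subseteq Z_k$. Proposition \ref{p:growth} gives
\[
\int_{Q_1}|\Phi-v|=\sum_{Q\in\mathcal P_{k'}(Q_1)}\int_{g_QQ}|\Phi-v|\le\#\mathcal P_{k'}(Q_1)\int_{Z_k}|\Phi-v|\longrightarrow0 .
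\]
Since $W$ is a countable union of admissible sets, $\Phi=v$ almost everywhere on $W$.
\end{proof}

\begin{proposition}\label{p:unique}
Every finite $S$-invariant Borel measure $\mu$ with $\mu(\Sigma)=0$ is a multiple of volume.
\end{proposition}

\begin{proof}
A Borel injection that moves each point along its $S$-orbit preserves $\mu$. By Lemma \ref{l:orbits}, $\mu$ therefore induces the same measure $\nu$ on both copies of $P^*$, and $\nu(D^jZ)=\nu(Z)$ whenever $D^j$ is injective on the Borel set $Z$.

Fix an admissible $Q_0$ of positive volume. For large $k$ the partition $\mathcal P_k(Q_0)$ has at least $c2^{nk}$ fat elements, since each element has volume at most $C2^{-nk}$. By Corollary \ref{c:cover}, there is $c_1>0$ such that the forward images of each fat element $Q$ cover
\[
Z_k=W[c_12^{-k-1},c_12^{-k}].
\]
A forward orbit meets $Z_k$ at most once, because each visit to $W$ divides the height by at least $8$. So $Z_k$ is covered by the images of countably many disjoint Borel subsets of $Q$ under injective branches of iterates of $D$. Hence $\nu(Z_k)\le\nu(Q)$. Summing over the fat elements gives $\nu(Z_k)\le C2^{-nk}$. Thus, for large $k$,
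\[
\nu(W(0,2^{-k}])\le C2^{-nk}.
\]

For any admissible $Q_1$, Proposition \ref{p:growth} now gives
\[
\nu(Q_1)\le\limsup_{k\to\infty}\ \#\mathcal P_k(Q_1)\,\nu(W(0,2^{-k}])\le CA\vol Q_1 ,
\]
with $C$ independent of $Q_1$. A null subset of $W$ can be covered by countably many admissible sets of arbitrarily small total volume: intersect small cubes with the finitely many cells that make up $W$. Hence $\nu$ is absolutely continuous on $W$. Every orbit in $P^*$ enters $W$, so $\mu$ is absolutely continuous. The conclusion follows from Theorem \ref{t:ergodic}.
\end{proof}

We end this section by showing that many orbits do not return too close to their starting point. From here on we identify $P$ with $P\times\{\dn\}$.

\begin{lemma}\label{l:slow}
Let $\Omega$ be an admissible set of positive volume. There is $\eta>0$ such that, for all large $N$, the points $z\in\Omega$ satisfying
\[
\dist(S^jz,z)\geq\eta N^{-1/n}\qquad\text{whenever } 0<|j|<N\text{ and }S^jz\in\Omega
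\]
form a set of volume at least $\frac12\vol\Omega$.
\end{lemma}

\begin{proof}
Let $\beta>0$ be small, and choose $k$ with $2^{-n}\beta<N2^{-nk}\le\beta$. Put $t=\eta N^{-1/n}$. We discard two subsets of $\Omega$.

The first consists of the points $z$ for which $S^jz\in W(0,2^{-k}]\times\{\up,\dn\}$ for some $|j|<N$. Since $S$ preserves volume, its volume is at most $CN2^{-nk}\le C\beta$.

The second consists of the points within distance $t$ of the boundary of their element of $\mathcal P_k(\Omega)$. By \eqref{e:steiner} and Proposition \ref{p:growth}(b), its volume is at most $Ct2^k\le C\eta\beta^{-1/n}$.

Choose $\beta$, and then $\eta$, so that each of these bounds is at most $\frac14\vol\Omega$.

Suppose that $z$ is not discarded, and that $z'=S^jz\in\Omega$ satisfies $0<|j|<N$ and $\dist(z,z')<t$. Then $z$ and $z'$ are distinct points of the same $Q\in\mathcal P_k(\Omega)$. The points $w=g_Qz$ and $w'=g_Qz'$ of $W$ are distinct, and their heights differ by a factor of at most $2$. Hence neither is a $D$-iterate of the other. Since $w'$ lies on the forward $D$-orbit of $z'$, it follows that $z'\notin\mathcal T(w)$.

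On the other hand $z\in\mathcal T(w)$. By Lemma \ref{l:orbits}, the $S$-orbit between $z$ and $z'$ passes through $(w,\up)$ or $(w,\dn)$. This puts $z$ in the first discarded set, a contradiction.
\end{proof}

\section{Weakly mixing PWIs on polytopes}\label{s:wm}

In this section we prove the main result. We place $Y$ inside the polytope and use the remaining space to form a tower over $S$. One cut in the tower is chosen at random.

\begin{theorem}\label{t:main}
Let $n\geq2$, and let $M$ be a polytope in $\mathbb E^n$, $\mathbb S^n$ or $\mathbb H^n$. There is a bijective PWI $T:M\to M$, together with two invariant half-open geodesic segments on each of which $T$ is a minimal $2$-IET, such that the following hold. Here $\Sigma$ denotes the union of the two segments.
\begin{enumerate}
\item[(a)] $T$ has no periodic points, and $\{T^jz:j\in\Z\}$ is dense in $M$ for every $z\in M\setminus\Sigma$.
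\item[(b)] Normalized volume is the only invariant Borel probability measure that gives zero mass to $\Sigma$.
\item[(c)] The frame extension $\hat T$ is weakly mixing for Haar measure. In particular, $T$ is weakly mixing for volume.
\end{enumerate}
If $M\subset\mathbb E^2$ and $\theta\notin\pi\mathbb Q$, then $T$ can be chosen so that all its rotation angles are integer multiples of $\theta$.
\end{theorem}

\begin{proof}
We begin by constructing a family of maps that all satisfy (a) and (b). Let $G_0$ be the translation group if $X$ is Euclidean, and let $G_0=G$ otherwise. Take $\ell$ so small that $M$ contains three disjoint images of $P$ under elements of $G_0$. Identify the union of two of them with $Y$.

Choose an open ball $B\subset W$, and a closed admissible cube $\Omega\subset B$ of the chart, with non-empty interior. Let $\Omega'$ be the copy of $\Omega$ in the third image of $P$. Cut $M\setminus(Y\cup\Omega')$ into finitely many small cells, and move each of them into $B$ by an element of $G_0$. This defines a PWI
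\[
\iota:M\setminus(Y\cup\Omega')\to B\subset Y .
\]

We extend $\iota$ to $\Omega'$ using two parameters. The first is a hyperplane $H=\{\langle z,\omega\rangle=b\}$ of the chart. It splits $\Omega$ into
\[
\Omega^+=\Omega\cap\{\langle z,\omega\rangle\geq b\}\qquad\text{and}\qquad\Omega^-=\Omega\setminus\Omega^+ .
\]
The second is an element $g$ of a small, relatively compact, symmetric neighbourhood $O$ of the identity in $G_0$, chosen so that $g\Omega\subset B$. After identifying $\Omega'$ with $\Omega$, let $\iota$ be the identity on $\Omega^+$ and let it be $g$ on $\Omega^-$.

For $z\in Y$, list the points $z_1,\dots,z_m$ of $\iota^{-1}(z)$ in the order of the atoms of $\iota$, and define $T=T_{H,g}$ by
\[
z\mapsto z_1\mapsto\dots\mapsto z_m\mapsto Sz .
\]
This is a bijective PWI of $M$. The first return maps of $T$ and $\hat T$ to $Y$ and to $\hat Y=\pi^{-1}(Y)$ are $S$ and $\hat S$. The return time is
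\[
\phi=\phi_0+\mathbf 1_{\Omega^+}+\mathbf 1_{g\Omega^-},
\]
where $\phi_0$ is constant on the cells of a finite partition and does not depend on $(H,g)$. The assertion about $\theta$ follows from the choice made after \eqref{e:rho}, since all the other isometries used are translations.

Each point of $M\setminus Y$ lies on the same $T$-orbit as its image under $\iota$. Every non-empty open subset of $M$ contains a ball that lies in $Y$ or in an atom of $\iota$. So (a) follows from Proposition \ref{p:minimal}. A $T$-invariant measure is determined by its restriction to $Y$, which is $S$-invariant, so (b) follows from Proposition \ref{p:unique}. By Theorem \ref{t:ergodic}, $\hat T$ is ergodic. It remains to choose $(H,g)$ so that $\hat T$ has no eigenvalue other than $1$.

\smallskip
\emph{A criterion for weak mixing.} Let $\mathbf m$ be normalized Haar measure on $\hat Y$. Fix a small $\varepsilon>0$, to be chosen below. For $t>0$ much smaller than $\varepsilon$, put $N=\lfloor\varepsilon/t\rfloor$. For a frame $u$, the frame $ua_t$ is its parallel translate by the distance $t$ along its first vector. Write
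\[
z_j=\pi(\hat S^ju),\qquad z_j'=\pi\big((\hat S^ju)a_t\big),
\]
and let $L_j$ be the geodesic segment of length $t$ that joins these points.

Call $u$ \emph{good} if none of $L_0,\dots,L_N$ meets the boundary of $\Omega$, of an atom of $S$, or of a cell of the partition for $\phi_0$. By \eqref{e:steiner} and invariance of $\mathbf m$,
\begin{equation}\label{e:good}
\mathbf m\{u\text{ is not good}\}\le C(N+1)t\le C\varepsilon .
\end{equation}
Here and below the constants do not depend on $\varepsilon$, $t$, $H$ or $g$. If $u$ is good, then $\hat S^j(ua_t)=(\hat S^ju)a_t$ for $0\le j\le N$, because $\hat S$ acts by left multiplication. For good $u$, set
\[
\Delta(u)=\sum_{j=0}^{N-1}\big(\phi(z_j')-\phi(z_j)\big),
\]
and define
\[
p_t(H,g)=\mathbf m\{u\text{ is good and }|\Delta(u)|=1\}.
\]

Suppose that $f\circ\hat T=\zeta f$ for a non-zero measurable function $f$. By ergodicity we may assume that $|f|=1$. On $\hat Y$ we have $f(\hat Su)=\zeta^{\phi(\pi u)}f(u)$. Hence, for almost every good $u$,
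\[
\frac{f\big((\hat S^Nu)a_t\big)}{f(\hat S^Nu)}=\zeta^{\Delta(u)}\,\frac{f(ua_t)}{f(u)} .
\]
Extend $f$ by $1$ outside $\hat Y$. Right translation is continuous in $L^1_{\mathrm{loc}}$ and $\hat S$ preserves $\mathbf m$, so both quotients tend to $1$ in measure as $t\to0$. Therefore
\begin{equation}\label{e:criterion}
\limsup_{t\to0}p_t(H,g)>0\quad\Longrightarrow\quad\zeta=1 .
\end{equation}

\smallskip
\emph{Choice of the parameters.} Choose $\omega$ uniformly on the unit sphere, $b$ uniformly in $[-100n\ell,100n\ell]$, and $g$ according to normalized Haar measure on $O$, all independently. We show that the expectation of $p_t(H,g)$ stays away from zero.

Let $\eta$ be given by Lemma \ref{l:slow}, and put $d=\eta N^{-1/n}$. For a given $u$, let
\[
J=\{0\le j<N:z_j\in\Omega\}.
\]
Call $j\in J$ \emph{isolated} if $\dist(z_j,z_l)\geq d$ for all $l\in J\setminus\{j\}$. Let $\mathcal N(u)$ be the number of isolated indices. By Lemma \ref{l:slow} and invariance of $\mathbf m$, for small $t$ we have $\int\mathcal N\,d\mathbf m\geq cN$. Since $\mathcal N\le N$, \eqref{e:good} gives, for small $\varepsilon$,
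\begin{equation}\label{e:isolated}
\int_{\{u\text{ good}\}}\mathcal N\,d\mathbf m\geq cN/2 .
\end{equation}

Fix a good $u$. For $j\in J$ the segment $L_j$ lies in $\Omega$. Let $\mathcal A_j$ be the event that exactly one of $z_j,z_j'$ belongs to $\Omega^+$. Then, for distinct $j,l\in J$,
\begin{equation}\label{e:crofton}
\mathbb P(\mathcal A_j)\geq ct,\qquad \mathbb P(\mathcal A_j\cap\mathcal A_l)\le\frac{Ct^2}{\dist(z_j,z_l)} .
\end{equation}
For the second bound, note that the event forces $|\langle z_j-z_l,\omega\rangle|\le4t$. This has probability at most $Ct/\dist(z_j,z_l)$. Given $\omega$, the event also confines $b$ to an interval of length $4t$.

Fix $l\in J$. The points $z_j$ with $j\neq l$ isolated are $d$-separated, and they are at distance at least $d$ from $z_l$. For $r\geq d$, at most $C(r/d)^n$ of them lie within distance $r$ of $z_l$. Summing over dyadic values of $r$, and using $n\geq2$, we get
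\[
\sum_{j\neq l,\ j\text{ isolated}}\frac1{\dist(z_j,z_l)}\le Cd^{-n}\le CN .
\]
Together with \eqref{e:crofton}, this shows that the probability that exactly one of the events $\mathcal A_j$, $j\in J$, occurs is at least
\begin{equation}\label{e:one}
\sum_{j\text{ isolated}}\Big(\mathbb P(\mathcal A_j)-\sum_{l\in J\setminus\{j\}}\mathbb P(\mathcal A_j\cap\mathcal A_l)\Big)\geq ct\,\mathcal N(u)-C\varepsilon^2 .
\end{equation}

Now fix $H$ as well. For any point $z$, the distribution of $g^{-1}z$ has uniformly bounded density with respect to volume. By \eqref{e:steiner}, the probability that some $L_j$ with $j<N$ meets $\partial(g\Omega^-)$ is at most $CNt\le C\varepsilon$. For small $\varepsilon$ this is less than $1/2$. If no such meeting occurs, then the terms $\phi_0$ and $\mathbf 1_{g\Omega^-}$ contribute nothing to $\Delta(u)$. If in addition exactly one $\mathcal A_j$ occurs, then $|\Delta(u)|=1$.

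Integrating \eqref{e:one} over the good frames and using \eqref{e:isolated}, we find that the expectation of $p_t(H,g)$ is at least $c\varepsilon-C\varepsilon^2$ for all small $t$. Fix $\varepsilon$ so that this number is positive. Since $0\le p_t\le1$, Fatou's lemma along a sequence $t\to0$ shows that $\limsup p_t(H,g)>0$ on a set of parameters of positive probability. By \eqref{e:criterion}, $\hat T$ is weakly mixing for these parameters.
\end{proof}

\begin{corollary}\label{c:exc}
For the maps of Theorem \ref{t:main}, the exceptional set is all of $M$. Moreover, there is no measurable $T$-invariant field that assigns to almost every point a non-empty finite set of unit tangent vectors.
\end{corollary}

\begin{proof}
If a ball missed the exceptional set, then all forward iterates of $T$ would be isometries on it. For small $r$, a set of pairs of positive measure would then stay at distance between $r$ and $2r$ for all time. This contradicts the ergodicity of $T\times T$.

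Given an invariant field as in the statement, the angle between the first vector of a frame and the nearest vector of the field would be a non-constant $\hat T$-invariant function.
\end{proof}

In particular, the planar examples are not polygon exchanges in disguise: no measurable change of frames reduces their rotations to a finite group.

\section{Questions and concluding remarks}\label{s:questions}

Theorem \ref{t:main} shows that neither curvature nor irrational rotation forces an invertible PWI to have periodic points or non-trivial invariant sets of positive volume. It is an existence result. The contour map uses the isometries of $D$ both forwards and backwards, and an arbitrary perturbation destroys this structure. Our proof therefore says nothing about typical PWIs, and it does not decide whether the exceptional set of the digital filter map \cite{ACP} has positive area.

We used the golden mean only through the separation and density estimates in Lemma \ref{l:entry}. We expect that no arithmetic condition on the isometries is really needed.

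\begin{conjecture}
For every finitely generated dense subgroup $\Gamma$ of $\SO(3)$, there is an ergodic bijective PWI of $\mathbb S^2$ all of whose isometries belong to $\Gamma$.
\end{conjecture}

The construction also suggests the following questions.
\begin{itemize}
\item Can the invariant segments be removed, so that a PWI of $\mathbb S^2$ has only dense orbits and only one invariant probability measure?
\item Are the maps of Theorem \ref{t:main} strongly mixing for some choice of the parameters?
\item Can a bijective PWI of a polygon be ergodic when every atom is rotated by the same irrational angle?
\item What is the least number of atoms of an ergodic PWI of the sphere or the hemisphere?
\end{itemize}

\end{document}
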